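\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{mathtools,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\bh}{\mathbf h}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Higher order uniformity in very short intervals]{Higher order uniformity of prime tuples and nilsequence discorrelation in almost all very short intervals}
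\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, under the generalised Riemann hypothesis, that prime $k$-tuples up to $X$ are Gowers uniform of every order for almost all choices of the shifts in $[1,H]$, as soon as $H/\log^2X\to\infty$. Hence the Green--Tao--Ziegler asymptotic for linear equations holds in almost all of these sets of prime tuples.

In the same range, the von Mangoldt function minus its Cram\'er model is orthogonal to any given nilsequence on almost all intervals of length $H$. This is the range of Selberg's theorem for the untwisted sum. For nilsequences the previous range was $H\geq X^{1/3+\eps}$.

The main new ingredient is unconditional. It is a type II estimate for intervals far shorter than both variables, obtained by sorting the solutions of $mn'-m'n=r$ into $\SL_2(\Z)$-orbits of small clusters of lattice points.
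\end{abstract}

\maketitle

\section{Introduction}
\subsection{Higher order uniformity results}
Our main result establishes higher order uniformity for the primes with shifts only slightly larger than $\log^2X$. Write $\mathcal P(y)=\prod_{p<y}p$ and
\[
\Lambda_y(n)=\frac{\mathcal P(y)}{\varphi(\mathcal P(y))}\1_{(n,\mathcal P(y))=1},\qquad \Lambda^\sharp=\Lambda_R,\qquad R=\exp(\log^{1/10}X),
\]
so that $\Lambda^\sharp$ is the Cram\'er model of \cite{MSTT}. For $\bh=(h_1,\dots,h_k)$ put
\[
\Lambda_\bh(n)=\prod_{i=1}^k\Lambda(n+h_i),\qquad \Lambda^\sharp_\bh(n)=\prod_{i=1}^k\Lambda^\sharp(n+h_i).
\]
Throughout, $H=H(X)$ is an integer with
\begin{equation}\label{eq:range}
H\leq X,\qquad H/\log^2X\to\infty,
\end{equation}
and GRH stands for the Riemann hypothesis for Dirichlet $L$-functions.

\begin{theorem}[Higher order uniformity of prime tuples]\label{thm:gowers}
Assume GRH and \eqref{eq:range}, and fix $k,s\geq1$. For all but $o(H^k)$ tuples $\bh\in[H]^k$ one has
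\[
\|\Lambda_\bh-\Lambda_\bh^\sharp\|_{U^s[X]}=o(1).
\]
\end{theorem}

The case $s=1$ is the Hardy--Littlewood conjecture for almost all tuples. The general case rests on a discorrelation estimate. Fix a filtered nilmanifold $G/\Gamma$, with the terminology of \cite[Section 2.3]{MSTT}, and a number $B$. A \emph{bounded family} $\cN$ is the set of all sequences $F(g(n)\Gamma)$, where $g$ is any polynomial sequence, $|F|\leq1$, and $F$ has Lipschitz constant at most $B$.

\begin{theorem}[Nilsequence discorrelation]\label{thm:discor}
Assume GRH and \eqref{eq:range}, and let $\cN$ be a bounded family. Uniformly for $\Phi_1,\dots,\Phi_H\in\cN$,
\[
\E_{x\in[X]}\Big|\sum_{j\leq H}(\Lambda-\Lambda^\sharp)(x+j)\Phi_j(x)\Big|^2=o(H^2).
\]
In particular, uniformly for $\Phi\in\cN$, all but $o(X)$ integers $x\leq X$ satisfy
\begin{equation}\label{eq:fixed}
\sum_{x<n\leq x+H}(\Lambda(n)-\Lambda^\sharp(n))\Phi(n)=o(H).
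\end{equation}
\end{theorem}

\textbf{Remarks.}
\begin{enumerate}
\item Matom\"aki, Pandey, Pliego, Ter\"av\"ainen and Wang \cite{MPPTW} proved \eqref{eq:fixed} for all $x\asymp X$ when $H\geq X^{3/5+\eps}$, lowering the exponent $5/8$ of \cite{MSTT}. For almost all $x$, Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT} reached $H\geq X^{1/3+\eps}$. These theorems are unconditional and let the nilsequence depend on the interval. We know of no shorter range in the literature, even on GRH and for the single sequence $e(\sqrt2n^2)$.

\item For $\Phi=1$, estimate \eqref{eq:fixed} is Selberg's theorem \cite{Selberg}. Any widening of the range \eqref{eq:range} would therefore improve that theorem.

\item More was known in problems that involve only linear phases. Prime pairs can be counted for almost all shifts up to $X^{8/33+\eps}$ \cite{MRT}. On GRH, almost all even numbers in $[X,X+H]$ are sums of two primes once $H/\log^6X\to\infty$ \cite{KPP}.

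\item For the M\"obius function, He and Wang \cite{HW} proved the analogue of \eqref{eq:fixed} for any $H\to\infty$. That argument relies on small prime factors, which are not available here.

\item A proof of GRH was announced by Alp\"oge \cite{Alpoge} in November 2026, and Liu \cite{Liu} has given a written account. Granting it, all of our theorems are unconditional. We have not checked that proof, so we keep GRH as a stated hypothesis. It enters only through \eqref{eq:selberg} below.
\end{enumerate}

\subsection{Unconditional results}
The minor arc part of Theorem~\ref{thm:discor} needs no information about zeros. See Section~\ref{ssec:notation} for the starred sum.

\begin{theorem}[Minor arcs]\label{thm:minor}
For every bounded family $\cN$ and $\eps>0$ there is $K$ with the following property. Let $h\leq\log^3X$ be an integer with $h/\log^2X\to\infty$. Let $\Phi_1,\dots,\Phi_h$ lie in the convex hull of $\cN$ and satisfy
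\begin{equation}\label{eq:minor}
\Big|\sum_{j\leq h}\Phi_j(x)\Big|^*\leq\frac hK\qquad\text{for all }x\in\Z.
\end{equation}
Then $\E_{x\in[X]}|\E_{j\in[h]}\Lambda(x+j)\Phi_j(x)|^2\leq\eps$ for all large $X$.
\end{theorem}

\begin{corollary}[Polynomial phases]\label{cor:poly}
Let $P$ be a fixed real polynomial with an irrational non-constant coefficient, and assume \eqref{eq:range}. For all but $o(X)$ integers $x\leq X$,
\[
\sum_{x<n\leq x+H}\Lambda(n)e(P(n))=o(H).
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:poly} assuming Theorem~\ref{thm:minor}]
Cover $[H]$ by at most $2H/h$ blocks of length $h=\min\{H,\lfloor\log^3X\rfloor\}$. Weyl's theorem is uniform in the starting point, so $\Phi_j(x)=e(P(x+j))$ satisfies \eqref{eq:minor} for every fixed $K$ once $X$ is large. This remains true if $j$ is restricted to a subinterval. Apply Theorem~\ref{thm:minor} to each block, with $3X$ in place of $X$.
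\end{proof}

\subsection{A result on linear patterns in prime tuples}
Theorem~\ref{thm:gowers} extends the theorem of Green, Tao and Ziegler \cite{GT10,GTmob,GTZ} from primes to prime tuples.

\begin{theorem}[Linear equations in prime tuples]\label{thm:linear}
Assume GRH and \eqref{eq:range}, and fix $k,d,t,L\geq1$. The following holds for all but $o(H^k)$ tuples $\bh\in[H]^k$. Let $\psi_1,\dots,\psi_t\colon\Z^d\to\Z$ be affine forms whose linear parts are non-zero and pairwise non-proportional, with coefficients of size at most $L$. Let $\mathcal K\subseteq[-X,X]^d$ be a convex body with $\psi_i(\mathcal K)\subseteq[1,X]$ for all $i$. Then
\[
\sum_{\mathbf n\in\mathcal K\cap\Z^d}\prod_{i=1}^t\prod_{j=1}^k\Lambda(\psi_i(\mathbf n)+h_j)=\vol(\mathcal K)\prod_p\beta_p+o(X^d),
\]
where
\[
\beta_p=\E_{\mathbf n\in(\Z/p\Z)^d}\prod_{i,j}\frac p{p-1}\1_{p\nmid\psi_i(\mathbf n)+h_j}.
\]
\end{theorem}

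For $k\geq2$ this system has infinite complexity. As an example, for almost all even $h\leq\log^{2+\eps}X$, the primes $p\leq X$ with $p+h$ prime contain the predicted number of arithmetic progressions of any fixed length. For some bounded $h$, the existence of such progressions is due to Pintz \cite{Pintz}; see \cite{BST} for other patterns.

\subsection{Plan for the paper}
Section~\ref{sec:lemmas} contains the facts about nilsequences and sieves that we need.

The type II estimates of \cite{MSTT,MRSTT} require one variable to be shorter than the interval. In our range both variables are much longer. Opening the square in Theorem~\ref{thm:minor} leads to the equation $mn'-m'n=r$ with $r$ tiny, which says that the lattice points $(m,n)$ and $(m',n')$ are almost parallel. In Section~\ref{sec:clusters} we remove the unknown coefficients by passing to clusters of four such points.

The shear $(m,n)\mapsto(m,n+lm)$ preserves all determinants, so each cluster moves in a long arithmetic progression. In Section~\ref{sec:typeII} we apply equidistribution theory along these progressions and obtain the type II estimate. The Diophantine lemma behind it is postponed to Section~\ref{sec:dioph}. Theorems~\ref{thm:minor} and~\ref{thm:discor} are proved in Section~\ref{sec:discor}, and Theorems~\ref{thm:gowers} and~\ref{thm:linear} in Section~\ref{sec:tuples}.

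Several ideas come from earlier work. The determinant equation is classical \cite{DFI}, and it also underlies the recent type II estimates for shifted primes \cite{OpenAI}. Grouping the solutions by $n/m$ in place of $mn'$ is related to the pyramids of Walsh \cite{Walsh}. Our use of Leibman's theorem follows Green and Tao \cite{GTmob}. The removal of sieve weights in Section~\ref{sec:tuples} is a form of the densification of Conlon, Fox and Zhao \cite{CFZ}.

\subsection{Limiting cases}
When $H\asymp\log^2X$, a sector in Section~\ref{sec:clusters} contains on average only boundedly many points with both coordinates free of small prime factors. Thus the minor arc argument stops at the same place as Selberg's theorem. When both variables are close to $X^{1/2}$, the progressions of clusters are short. We discard this range with a sieve, and our savings are only qualitative.

A progression of clusters visits widely separated intervals, and we need the same nilsequence on all of them. We therefore cannot let $\Phi$ depend on $x$ in \eqref{eq:fixed}. In particular, we do not improve the exponents $3/5$ and $1/3$ for Gowers norms taken over one short interval, and we do not treat tuples such as $(0,h,2h)$.

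\subsection{Notation}\label{ssec:notation}
We write $[N]=\{1,\dots,\lfloor N\rfloor\}$, $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The symbol $\E$ denotes an average, and $U^s[N]$ is the normalised Gowers norm on $[N]$, as in \cite{GT10}. The expression $|\sum_{n\in I}f(n)|^*$ is the maximum of $|\sum_{n\in J}f(n)|$ over arithmetic progressions $J\subseteq I$. A term $o(1)$ tends to zero as $X\to\infty$ with the other parameters fixed. A term $o_w(1)$ is independent of $X$ and tends to zero as $w\to\infty$. We always put $W=\mathcal P(w)$.

For $n\neq0$ let $\varrho(n)=|n|/\varphi(|n|)$ and $\fs_w(n)=\sum_{p\mid n,\,p\geq w}1/p$. If $J\subseteq[-3X,3X]$ is an interval of length at least $\log^2X$ and $A$ is fixed, then
\begin{equation}\label{eq:averages}
\E_{n\in J\setminus\{0\}}\varrho(n)^A\ll1,\qquad \E_{n\in J\setminus\{0\}}\fs_w(n)^2\ll1/w+o(1).
\end{equation}
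Indeed, the primes above $\log X$ contribute a bounded factor to $\varrho$ and $o(1)$ to $\fs_w$. For the other primes, expand and use that the multiples of $q$ have density at most $1/q+1/|J|$.

\section{Nilsequence and sieve lemmas}\label{sec:lemmas}

A bounded family is closed under substitutions $n\mapsto a+qn$, under conjugation, and under multiplication by scalars of modulus at most $1$. Products of members of two bounded families lie in a third. Call a polynomial sequence $g$ \emph{$(K,N)$-irrational} if there is no non-trivial horizontal character $\chi$ of modulus at most $K$ for which the real polynomial $\chi\circ g(n)=\sum_d\alpha_dn^d$ satisfies $\|\alpha_d\|\leq KN^{-d}$ for all $d\geq1$.

\begin{lemma}[Known results on nilsequences]\label{lem:nil}
The following hold for large $N$.
\begin{enumerate}[label=(\roman*)]
\item Given a bounded family $\cN$ of degree $s$ and $\eps>0$, there is $C$ such that
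\[
|\E_{n\in[N]}f(n)\Phi(n)|\leq C\|f\|_{U^{s+1}[N]}+\eps\E_{n\in[N]}|f(n)|
\]
for all $\Phi\in\cN$ and all functions $f$.
\item Given $s\geq2$ and $\delta>0$, there are $\delta'>0$ and a bounded family $\cN$ with the following property. If $f$ is real, $|f|\leq\nu$, $\|\nu-1\|_{U^{2s}[N]}\leq\delta'$ and $\|f\|_{U^s[N]}\geq\delta$, then $|\E_{n\in[N]}f(n)\Phi(n)|\geq\delta'$ for some $\Phi\in\cN$.
\item Given $G/\Gamma$ and $\delta>0$, there is $K$ with the following property. If $F$ has mean zero and Lipschitz norm at most $1/\delta$, and $g$ is $(K,N)$-irrational, then $|\sum_{|n|\leq N}F(g(n)\Gamma)|^*\leq\delta N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite[Proposition 11.2]{GT10}, together with the lifting of polynomial nilsequences to linear ones in \cite[Appendix C]{GTZ}. Part (ii) is the inverse theorem \cite{GTZ} in the relative form of \cite[Theorem 5.1]{DK}. Part (iii) is the quantitative Leibman theorem \cite[Theorem 2.9]{GTnil}; see \cite[Section 2.3]{MSTT} for the version with progressions.
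\end{proof}

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $\cN$ be a bounded family and $\eps>0$. For each $T\in\N$ there are an integer $B_T$ and a finite set $\mathcal F_T$ of filtered nilmanifolds such that the following holds. For every function $K\colon\N\to\N$ there is $T_1$ such that, for all large $N$ and all $\Phi\in\cN$, some $T\leq T_1$ has the following property. Split $[N]$ into $B_T$ equal intervals, and each of these into residue classes modulo $B_T$. On each resulting progression $I$,
\[
\Phi(n)=c_I+F_I(g_I(n)\Gamma_I)+O(\eps),
\]
where $|c_I|\leq1$, $G_I/\Gamma_I\in\mathcal F_T$, the function $F_I$ has mean zero and Lipschitz norm at most $B_T$, and $g_I$ is $(K(T),N)$-irrational.
\end{lemma}

\begin{proof}
Let $\Phi(n)=F(g(n)\Gamma)$. We use the factorisation theorem \cite[Theorem 1.19]{GTnil}, in the form with an arbitrary function $K'$ given in \cite[Section 5]{FH}. It provides $T=O_{\cN,K'}(1)$ and a factorisation $g=\beta g'\gamma$. Here $\beta$ is $(T,N)$-smooth, $\gamma$ is $T$-rational, $\gamma(n)\Gamma$ has period at most $T$, and $g'$ is $(K'(T),N)$-irrational in one of $O_T(1)$ subnilmanifolds $G'/(G'\cap\Gamma)$.

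Take $B_T$ to be a large multiple of $T!$. On $I$ we have $\gamma(n)\Gamma=\gamma_0\Gamma$, with $O_T(1)$ possibilities for $\gamma_0$, and we may replace $\beta(n)$ by a constant $\beta_0$ at the cost $O(\eps)$. The function $y\mapsto F(\beta_0y\gamma_0\Gamma)$ has Lipschitz norm $O_T(1)$ on $G'/(G'\cap\gamma_0\Gamma\gamma_0^{-1})$. Let $c_I$ be its mean and $F_I$ the remainder. The two lattices in $G'$ are commensurable, so $g'$ is $(K(T),N)$-irrational for the new lattice if $K'$ grows fast enough.
\end{proof}

\begin{lemma}[Vinogradov's lemma]\label{lem:vino}
For $t,d\geq1$ there is $C$ such that the following holds for $0<\delta<1/2$, $L\geq\delta^{-C}$ and $0<\eps\leq\delta^C$. Let $p(\mathbf x)=\sum_{\mathbf e}\theta_{\mathbf e}\mathbf x^{\mathbf e}$ be a real polynomial of degree at most $d$ in $t$ variables. Suppose that $\|p(\mathbf x)\|\leq\eps$ at $\delta L^t$ or more integer points of $[-L,L]^t$. Then there is $1\leq q\leq\delta^{-C}$ with $\|q\theta_{\mathbf e}\|\leq\delta^{-C}\eps L^{-|\mathbf e|}$ for all $\mathbf e$.
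\end{lemma}

\begin{proof}
The case $t=1$ is \cite[Lemma 2.3]{MSTT}. In general, apply it in the first variable on each line containing $\gg\delta L$ of the points, and pigeonhole on $q$. Then apply the induction hypothesis to each coefficient, viewed as a polynomial in the other variables.
\end{proof}

We use the fundamental lemma of the sieve in the form \cite[Lemma 6.3]{IK}. For primes below $z$ and level $D=z^u$, it supplies upper and lower bound weights of modulus at most $1$ whose main terms have relative error $O(e^{-u})$.

The Euler products that arise all have the following shape. The factors satisfy $0\leq\beta_p\leq(1-1/p)^{-k}$ and $\beta_p=1+O(1/p)$, and $\beta_p=1+O(p^{-2})$ unless $p$ divides some $\Delta\neq0$. By telescoping, $\fS_y=\prod_{p<y}\beta_p$ then satisfies, for $y\geq w$,
\begin{equation}\label{eq:euler}
\fS_y\ll\varrho(\Delta)^k,\qquad \fS_y-\fS_w\ll\varrho(\Delta)^k\big(1/w+\fs_w(\Delta)\big).
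\end{equation}

A \emph{sieve system of dimension $k$} is a choice of sets $\Omega_p\subset\Z/p\Z$ with $|\Omega_p|\leq\min\{k,p-1\}$. Its normalised indicator function is
\[
\sigma_y(n)=\prod_{p<y}\Big(1-\frac{|\Omega_p|}p\Big)^{-1}\1_{n\notin\Omega_p}.
\]

\begin{lemma}[Sifted sets]\label{lem:sieve}
Fix $k,t\geq1$ and a bounded family $\cN$. There is $c>0$ such that the following hold for fixed $u,w\geq1/c$ as $N\to\infty$, uniformly for $w\leq z\leq N^{1/u}$ and for all sieve systems of dimension $k$.
\begin{enumerate}[label=(\roman*)]
\item There is $\sigma^+\geq0$, vanishing wherever $\sigma_w$ does, with $\sigma_z\leq(1+O(e^{-cu}))\sigma^+$ and the following property. For $\sigma_w(b)\neq0$ put $\nu_b(n)=\sigma^+(Wn+b)/\sigma_w(b)$. Take at most $t$ affine forms $\psi_i$ in $d\leq t$ variables, with non-zero and pairwise non-proportional linear parts whose coefficients have size at most $t$. Then, for any such residues $b_i$ and any convex $\mathcal K\subseteq[-N,N]^d$,
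\[
\sum_{\mathbf n\in\mathcal K\cap\Z^d}\prod_i\nu_{b_i}(\psi_i(\mathbf n))=(1+O(1/w))\vol(\mathcal K)+o(N^d).
\]
If $z\leq\exp(\sqrt{\log N})$, one may take $\sigma^+=\sigma_z$.
\item For every $\Phi\in\cN$ and every interval $I$ of length at most $N$,
\[
\sum_{n\in I}(\sigma_z(n)-\sigma_w(n))\Phi(n)\ll(e^{-cu}+o_w(1)+o(1))N.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof of (i).} Put $R_0=\min\{z,\exp(\sqrt{\log N})\}$. Let $\lambda_q$ be the upper bound weights of level $N^{1/(10t)}$ for the primes in $[R_0,z)$. Write $\Omega_q$ for the set of classes modulo $q$ that lie in $\Omega_p$ for every $p\mid q$. Set
\[
\theta(n)=\sum_q\lambda_q\1_{n\in\Omega_q},\qquad
\bar\theta=\sum_q\lambda_q\frac{|\Omega_q|}q=(1+O(e^{-cu}))\prod_{R_0\leq p<z}\Big(1-\frac{|\Omega_p|}p\Big),
\]
and $\sigma^+=\sigma_{R_0}\theta/\bar\theta$. The majorisation is clear.

Expand each copy of $\theta$. A tuple $\mathbf q=(q_i)$ confines $\mathbf n$ to a union of residue classes, of density $\delta(\mathbf q)$ say. Sieve these classes by the primes in $[w,R_0)$, with level $N^{1/10}$. Modulo any $p\geq w$, any two of the forms $W\psi_i+b_i$ are jointly equidistributed. Hence the main term is $\delta(\mathbf q)\vol(\mathcal K)\prod_{w\leq p<R_0}(1+O(p^{-2}))$, with a product independent of $\mathbf q$. The relative error is $O(\exp(-\sqrt{\log N}/10))$, which is acceptable since $\sum_{\mathbf q}\delta(\mathbf q)$ and $1/\bar\theta$ are at most $\log^{O(1)}N$. The errors from counting lattice points total $O(N^{d-1/2})$.

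If the $q_i$ are pairwise coprime, then $\delta(\mathbf q)=\prod_i|\Omega_{q_i}|/q_i$. A prime dividing two of them contributes a factor $O(p^{-2})$ to each side. Such tuples exist only if $R_0=\exp(\sqrt{\log N})$, and they contribute $O(R_0^{-1}\log^{O(1)}N)$ in total. Thus the sum over $\mathbf q$ cancels the factors $1/\bar\theta$, up to $o(1)$.

\textbf{Proof of (ii).} Let $s$ be the degree of $\cN$, and use (i) with $t=2^{s+1}$. The case of one form and the fundamental lemma give $\sum_I|\sigma^+-\sigma_z|\ll(e^{-cu}+1/w+o(1))N$. Now split into classes $b$ modulo $W$. On each class, (i) applied to subsets of a cube shows that the restriction of $\nu_b-1$ to the relevant interval has $U^{s+1}$ norm $o_w(1)+o(1)$ at scale $N/W$. Its mean absolute value is $O(1)$. Apply Lemma~\ref{lem:nil}(i) and sum over $b$, using $\E_b\sigma_w(b)=1$.
\end{proof}

\begin{lemma}[Shifted products]\label{lem:shifted}
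Fix $k$ and a bounded family $\cN$. There is $c>0$ such that the following holds for fixed $u,w\geq1/c$. Let $y_1,\dots,y_k\in[w,X^{1/u}]$. Let $\mathbf a$ range over $J_1\times\dots\times J_k$, where the $J_i\subseteq[0,3X]$ are intervals of length at least $\log^2X$. Let $I$ be an interval of length at most $3X$. Then
\begin{gather*}
\E_{\mathbf a}\sum_{x\in I}\prod_i\Lambda_{y_i}(x+a_i)\ll X,\\
\E_{\mathbf a}\sup_{\Phi\in\cN}\Big|\sum_{x\in I}\Big(\prod_i\Lambda_{y_i}(x+a_i)-\prod_i\Lambda_w(x+a_i)\Big)\Phi(x)\Big|\ll(e^{-cu}+o_w(1)+o(1))X.
\end{gather*}
\end{lemma}

\begin{proof}
Suppose that the $a_i$ are distinct. Put $\Omega_p=\{-a_i:y_i>p\}$, $z=X^{1/u}$ and $\Delta=\prod_{i<j}(a_i-a_j)$. If some $\Omega_p$ is all of $\Z/p\Z$, both products vanish. Otherwise they equal $\fS_z\sigma_z(x)$ and $\fS_w\sigma_w(x)$, with Euler products as in \eqref{eq:euler}. Both claims for these tuples follow from Lemma~\ref{lem:sieve}(ii), \eqref{eq:euler}, \eqref{eq:averages} and H\"older's inequality.

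The tuples with exactly $k-m$ distinct entries have density $O(\log^{-2m}X)$. Bound the $m$ repeated factors by $O(\log^mX)$ and use $\varrho(n)\ll\log\log X$ for the differences. For $m\geq1$ the contribution is $o(X)$.
\end{proof}

\section{Bounding type II correlations via clusters of lattice points}\label{sec:clusters}

In Sections~\ref{sec:clusters}, \ref{sec:typeII} and~\ref{sec:dioph} we fix $\eta>0$ and assume that
\[
X^\eta\leq M\leq X^{1/2-\eta},\qquad h\leq\log^4X,\qquad h/\log^2X\to\infty.
\]
We write
\[
N=X/M,\qquad Z=N/M\geq X^{2\eta},\qquad Y=M/\sqrt h,\qquad z=X^{1/u},
\]
so that $ZY^2=X/h$. The constant $u$ is large in terms of $\eta$. Implied constants and $c>0$ may depend on $\eta$. They do not depend on $u$ or $w$ unless we say so.

Let $\cV$ be the set of primitive vectors $P=(m,n)$ with $M\leq m<2M$ and $N/4\leq n\leq3N$. Put $\det(P,P')=mn'-m'n$ and $\mu_y(P)=\Lambda_y(m)\Lambda_y(n)$. For $2\leq k\leq4$, a \emph{$k$-cluster} is a tuple of distinct points $P_i=(m_i,n_i)\in\cV$ such that all the determinants $r_{ij}=\det(P_i,P_j)$ have size at most $8h$. We put $\Delta=\prod_{i<j}r_{ij}\neq0$.

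Given $P$ and $r$, at most one $P'\in\cV$ has $\det(P,P')=r$, because two solutions differ by a multiple of $P$. Hence, for any $i\neq j$ and any $r$,
\begin{equation}\label{eq:prescribed}
\#\{k\text{-clusters with }r_{ij}=r\}\ll Xh^{k-2}.
\end{equation}

Regard a cluster as a $2\times k$ matrix with columns $P_i$. Its \emph{type} $\tau$ is its orbit under left multiplication by $\SL_2(\Z)$. The $r_{ij}$ depend only on $\tau$. Let $N_y(\tau)$ be the sum of $\prod_i\mu_y(P_i)$ over the clusters of type $\tau$.

\begin{lemma}[Counting clusters]\label{lem:count}
Let $2\leq k\leq4$.
\begin{enumerate}[label=(\roman*)]
\item We have $\sum_\tau N_z(\tau)\ll Xh^{k-1}$. If a set of types contains at most $\delta Xh^{k-1}$ clusters, then it contributes $O((\delta^{1/2}+o(1))Xh^{k-1})$ to this sum.
\item We have $\sum_\tau|N_z(\tau)-N_w(\tau)|\ll(e^{-cu}+w^{-1/2}+o(1))Xh^{k-1}$.
\end{enumerate}
\end{lemma}

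\begin{proof}
Each type has a representative $(v_1,\dots,v_k)$ with $v_1=(1,0)$, $v_i=(x_i,r_{1i})$ and $0\leq x_2<|r_{12}|$. Since $r_{2i}=x_2r_{1i}-x_ir_{12}$, all entries are $O(h)$. So there are $h^{O(1)}$ types.

The clusters of this type are given by $m_i=\xi\cdot v_i$ and $n_i=\xi'\cdot v_i$, where $\xi,\xi'$ are the rows of a matrix $\gamma\in\SL_2(\Z)$. The row $\xi$ is any primitive vector in $MD$, where $D$ is the bounded polygon defined by $1\leq x\cdot v_i<2$ for all $i$. Given $\xi$, we have $\xi'=\xi_0'+l\xi$ with $|\xi_0'|\ll M$ and $l\in\Z$. Thus $n_i=lm_i+O(Mh)$. Up to an error $O(h)$ in the endpoints, $l$ therefore runs over $ZJ(\xi/M)$, where
\[
J(x)=\bigcap_i\Big[\frac1{4\,x\cdot v_i},\frac3{x\cdot v_i}\Big]
\]
has length $\asymp1$.

Prescribing $\gamma$ modulo $q$ prescribes $\xi$ and $l$ modulo $q$. Sum over $l$, and then over primitive $\xi$ by M\"obius inversion. The number of clusters in any one class of $\SL_2(\Z/q\Z)$ is found to be
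\[
\frac{V(\tau)}{|\SL_2(\Z/q\Z)|}+O(X^{1-\eta/2}),\qquad V(\tau)=\frac6{\pi^2}X\int_D|J(x)|\,dx.
\]
The fundamental lemma with level $X^{\eta/20}$ now gives, for $2\leq y\leq z$,
\[
N_y(\tau)=(1+O(e^{-cu}))V(\tau)\prod_{p<y}\beta_p+O(X^{1-\eta/4}).
\]
Here $\beta_p$ is $(1-1/p)^{-2k}$ times the proportion of $\gamma\in\SL_2(\Z/p\Z)$ for which no $m_i$ or $n_i$ vanishes. Each of these $2k$ entries vanishes with probability $1/(p+1)$. If $p\nmid\Delta$, any two vanish together with probability $O(p^{-2})$. So \eqref{eq:euler} applies, with $2k$ in place of $k$.

By the case $q=1$, a sum over types weighted by $V(\tau)$ is a sum over clusters, up to a negligible error. By \eqref{eq:prescribed}, \eqref{eq:averages} and H\"older's inequality, the sums of $\varrho(\Delta)^{16}$ and of $\fs_w(\Delta)^2$ over all $k$-clusters are $O(Xh^{k-1})$ and $O((1/w+o(1))Xh^{k-1})$ respectively. Both claims follow from the Cauchy--Schwarz inequality.
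\end{proof}

Divide the range of the slope $n/m$ into $O(X/h)$ intervals of length $h/M^2$. The points of $\cV$ with slope in one interval form a \emph{sector} $S$. Two points in the same sector have determinant at most $4h$ in size, so $|S|\ll h$. Let $S^*$ be the union of $S$ and the ten sectors on each side of it. Every cluster that meets $S$ lies in $S^*$.

\begin{lemma}[Most sectors are well rounded]\label{lem:round}
Let $A\geq1$. For all but $O(X/(Ah))$ sectors $S$ there is $\gamma\in\SL_2(\Z)$ with $S^*\subseteq\gamma[-L,L]^2$, where $L\asymp A\sqrt h$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, for each slope $\rho$ there is a primitive vector $P_0=(m_0,n_0)$ with $1\leq m_0\leq Y$ and $|m_0\rho-n_0|\leq1/Y$. The $\rho\ll Z$ for which one can take $m_0\leq Y/A$ have measure $O(Z/A)$. Hence all but $O(X/(Ah))$ of the slope intervals contain some $\rho$ with $m_0>Y/A$.

Complete $P_0$ to a basis of determinant $1$ by $P_1=(m_1,n_1)$ with $0\leq m_1<m_0$. Then $|m_1\rho-n_1|\ll A/Y$. Every $P=(m,n)\in S^*$ has $|m\rho-n|\ll h/M$. Up to sign, its coordinates in this basis are
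\[
\det(P_i,P)=m_i(n-m\rho)-m(n_i-m_i\rho)\ll A\sqrt h\qquad(i=0,1).\qedhere
\]
\end{proof}

Let $\kappa$ be a bounded function on $\cV^2$, supported on the pairs with $0<|\det(P,P')|<h$. Define
\begin{equation}\label{eq:C}
\cC_y(\kappa)=\sum_{P_1,\dots,P_4\in\cV}\kappa(P_1,P_3)\overline{\kappa(P_1,P_4)}\,\overline{\kappa(P_2,P_3)}\kappa(P_2,P_4)\prod_{i=1}^4\mu_y(P_i).
\end{equation}

\begin{lemma}[Removing the coefficients]\label{lem:box}
If $f,f'\ll u^2\mu_z$ on $\cV$, then
\[
\frac1{Xh}\Big|\sum_{P,P'\in\cV}f(P)f'(P')\kappa(P,P')\Big|\ll u^4\Big(\frac{\cC_z(\kappa)}{Xh^3}\Big)^{1/4}.
\]
For $y=z$ and for fixed $y$, the quadruples in \eqref{eq:C} that are not clusters contribute $o(Xh^3)$.
\end{lemma}

\begin{proof}
Since $\mu_z(P)\ll\log^2X$ and $\mu_z(\cV)\ll X$, Lemma~\ref{lem:count}(i) gives
\[
\sum_S\mu_z(S^*)^2\ll\sum_S\mu_z(S)^2\ll Xh+X\log^2X\ll Xh.
\]
Apply the Cauchy--Schwarz inequality in $P'$, and then in the resulting pair of points of $S$. The terms with $P\in S$ contribute $O(u^4\mu_z(S^*)\cC_S^{1/4})$, where
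\[
\cC_S=\sum_{P_1,P_2\in S}\mu_z(P_1)\mu_z(P_2)\Big|\sum_{P'}\mu_z(P')\kappa(P_1,P')\overline{\kappa(P_2,P')}\Big|^2.
\]
By positivity, $\sum_S\cC_S\leq\cC_z(\kappa)$. H\"older's inequality bounds the sum over sectors by $O(u^4(Xh)^{1/2}(X/h)^{1/4}\cC_z(\kappa)^{1/4})$, which is the first claim.

In a non-zero term of \eqref{eq:C}, any two slopes differ by at most $2h/M^2$, so all determinants have size at most $8h$. Such a quadruple is a cluster unless $P_1=P_2$ or $P_3=P_4$. By Lemma~\ref{lem:count}(i), or by \eqref{eq:prescribed} when $y$ is fixed, these terms contribute $O(Xh^2\log^2X+Xh\log^4X)=o(Xh^3)$.
\end{proof}

\section{A type II estimate for very short intervals}\label{sec:typeII}

Let $a,b$ be functions of modulus at most $\log X$, supported on integers with no prime factor below $X^\eta$. Assume that $a$ is also supported on $[M,2M)$, and write $f=a*b$. Then $f\ll\log^2X$ on $[3X]$ and $\sum_{n\leq3X}|f(n)|\ll X$. All statements in this section are uniform in $M$, $a$ and $b$.

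\begin{proposition}[Type II estimate]\label{prop:typeII}
For every bounded family $\cN$ and $\eps>0$ there is $K$ such that the following holds for large $X$. If $\Phi_1,\dots,\Phi_h\in\conv\cN$ satisfy \eqref{eq:minor}, then
\[
\E_{X<x\leq2X}\big|\E_{j\in[h]}f(x+j)\Phi_j(x)\big|^2\leq\eps.
\]
\end{proposition}

For a collection of sequences $\Psi=(\Psi_r)_{0<|r|<h}$ we study the linear functional
\[
\cB(\Psi)=\frac1{Xh}\sum_{0<|r|<h}\ \sum_{X<x\leq2X}f(x)\overline{f(x-r)}\Psi_r(x).
\]
Write $x=mn'$ and $x-r=m'n$. A common prime factor of $m$ and $n$ would divide $r$, which is impossible, and the same holds for $m',n'$ and for $m,m'$. Hence $P=(m,n)$ and $P'=(m',n')$ lie in $\cV$, and
\begin{equation}\label{eq:Bdet}
\cB(\Psi)=\frac1{Xh}\sum_{P,P'\in\cV}a(m)\overline{b(n)}\cdot\overline{a(m')}b(n')\cdot\kappa(P,P').
\end{equation}
Here $\kappa(P,P')=\Psi_r(mn')\1_{X<mn'\leq2X}$ if $r=\det(P,P')$ satisfies $0<|r|<h$, and $\kappa(P,P')=0$ otherwise. Since $a(m)\overline{b(n)}\ll u^2\mu_z(P)$, Lemma~\ref{lem:box} applies.

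We also have a trivial bound. If $\delta>0$ is fixed and $|\Psi_r|\leq\1_I$ for an interval $I$ of length $\delta X$, then for large $X$
\begin{equation}\label{eq:trivial}
\cB(\Psi)\ll\delta,
\end{equation}
even with absolute values inside \eqref{eq:Bdet}. Indeed, for given $m,m',r$ the solutions $(n,n')$ form a progression with $O(\delta Z)$ terms. An upper bound sieve leaves $O(\varrho(r)\delta Z/\log^2X)$ of them. There are $O(M^2/\log^2X)$ pairs $(m,m')$, and each term has size at most $\log^4X$.

\subsection{Linear phases in the shift}

\begin{lemma}\label{lem:linear}
For $Q\geq1$ and $\eps>0$ there is $K_1$ such that the following holds for large $X$. Let $I\subseteq(X,2X]$ be a progression of modulus $Q$, and let $\Psi_r(x)=e(\alpha r)\1_I(x)$. Then $|\cB(\Psi)|\leq\eps$, unless $\|q\alpha\|\leq K_1/h$ for some $1\leq q\leq K_1$.
\end{lemma}

\begin{proof}
Split the range of $m$ into classes modulo $Q$ and into intervals of length $\delta M$. On each piece the condition $mn'\in I$ can be replaced by a condition on $n'$ alone. This affects only terms with $mn'$ within $O(\delta X)$ of an endpoint of $I$, and these total $O(\delta)$ by \eqref{eq:trivial}. By Lemma~\ref{lem:box}, it therefore suffices to make $u^{16}\cC_z(\kappa)/(Xh^3)$ arbitrarily small for
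\[
\kappa(P,P')=e(\alpha\det(P,P'))\1_{0<|\det(P,P')|<h}.
\]
For this kernel the product of the four values of $\kappa$ in \eqref{eq:C} depends only on the type. Lemmas~\ref{lem:count}(ii) and~\ref{lem:box} give
\[
\cC_z(\kappa)=\cC_w(\kappa)+O((e^{-cu}+w^{-1/2}+o(1))Xh^3).
\]
Fix $u$ and then $w$ large. It remains to bound $\cC_w(\kappa)$.

For a matrix $\mathsf A$ write $\|\mathsf A\|_4^4=\operatorname{tr}(\mathsf A\mathsf A^*\mathsf A\mathsf A^*)$. This norm does not increase on passing to a submatrix, or on multiplying rows and columns by numbers of modulus at most $1$. Group the terms of $\cC_w(\kappa)$ by the sector of $P_1$ and use positivity as before. This gives $\cC_w(\kappa)\ll_w\sum_S\|\kappa|_{S^*\times S^*}\|_4^4$. By Lemma~\ref{lem:round},
\[
\cC_w(\kappa)\ll_w\frac{Xh^3}A+\frac Xh\|\kappa_L\|_4^4,
\]
where $\kappa_L$ is given by the same formula as $\kappa$ on the integer points of $[-L,L]^2$. Fix $A$ large.

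Consider the inner product of the rows of $\kappa_L$ indexed by $v_1$ and $v_2$, and let $x$ be the first coordinate of $v_1-v_2$. On each vertical line it is a geometric sum over an interval with at most two points removed. Hence it is $O(L\min\{L,\|\alpha x\|^{-1}\})$, and
\[
\|\kappa_L\|_4^4\ll L^5\sum_{|x|\leq2L}\min\{L,\|\alpha x\|^{-1}\}^2.
\]
If this exceeds a given small multiple of $L^8$, then $\|\alpha x\|\ll1/L$ for $\gg L$ values of $x$. Lemma~\ref{lem:vino} then gives $\|q\alpha\|\ll L^{-2}\ll1/h$ with $q\ll1$.
\end{proof}

\subsection{Irrational nilsequences}

\begin{lemma}\label{lem:irrational}
For every $G/\Gamma$, $B\geq1$ and $\eps>0$ there is $K$ such that the following holds for large $X$. Let $I\subseteq(X,2X]$ be a progression of modulus at most $B$, and let $\Psi_r(x)=F_r(g_r(x)\Gamma)\1_I(x)$. Suppose that each $F_r$ has mean zero and Lipschitz norm at most $B$, and that $g_r$ is $(K,X)$-irrational whenever $F_r\neq0$. Then $|\cB(\Psi)|\leq\eps$.
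\end{lemma}

The arithmetic input for Lemma~\ref{lem:irrational} is the next statement, whose proof is in Section~\ref{sec:dioph}. Sums and products over $ij$ always run over $i\in\{1,2\}$ and $j\in\{3,4\}$.

\begin{lemma}[Diophantine lemma]\label{lem:dioph}
Fix $d\geq1$ and $\delta>0$, and let $\alpha_{ij}\colon\Z\to\R$ be four arbitrary functions. Let $\mathcal G$ be a set of at least $\delta h^4$ quadruples $(v_1,\dots,v_4)$ of primitive vectors in $\Z^2$ with $|v_i|\leq\sqrt h/\delta$. Write $r_{ij}=\det(v_i,v_j)$ and $\Delta=\prod_{i<j}r_{ij}$. Suppose that every quadruple in $\mathcal G$ has $\Delta\neq0$ and $\varrho(\Delta)\leq1/\delta$, and that the binary form
\[
\Pi(\xi)=\sum_{ij}\alpha_{ij}(r_{ij})(\xi\cdot v_i)^d(\xi\cdot v_j)^d
\]
satisfies
\begin{equation}\label{eq:weighted}
\sum_{\substack{\xi\in\Z^2,\ |\xi|\leq Y/\delta\\ \|\Pi(\xi)\|\leq Z^{-d}/\delta}}\ \prod_{i=1}^4\Lambda_z(\xi\cdot v_i)\geq\delta Y^2.
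\end{equation}
Then, for large $X$, there is $1\leq q\ll1$ such that at least half of the quadruples satisfy $\|q\alpha_{ij}(r_{ij})\|\ll X^{-d}$ for all four $ij$. The constants depend only on $d,\delta,\eta,u$.
\end{lemma}

We record an upper bound for the weights in \eqref{eq:weighted}. Let $\mathcal Q$ be the intersection of a square of side at least $Y^{1/2}$ with a residue class in $\Z^2$ modulo $q\leq\log^{O(1)}X$. Sieving by the primes $p<z$ with $p\nmid q\Delta$ gives
\begin{equation}\label{eq:cell}
\sum_{\xi\in\mathcal Q}\prod_{i=1}^4\Lambda_z(\xi\cdot v_i)\ll\varrho(q)^4\varrho(\Delta)^4|\mathcal Q|.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:irrational} assuming Lemma~\ref{lem:dioph}]
Suppose that $|\cB(\Psi)|>\eps$. By \eqref{eq:Bdet} and Lemma~\ref{lem:box}, the $4$-clusters contribute $\gg\eps^4u^{-16}Xh^3$ to $\cC_z(\kappa)$.

\textbf{Step 1: removing the weights along a progression.}
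As in the proof of Lemma~\ref{lem:count}, the clusters with a given type and given $m_1,\dots,m_4$ are those with $P_i=(m_i,n_i+lm_i)$, where $l$ runs over an interval of length $\asymp Z$. We choose $n_i$ so that this interval contains $0$, and call such a set of clusters a \emph{line}.

On a line of non-zero weight, no $m_i$ has a prime factor below $z$. Hence $\prod_i\Lambda_z(n_i+lm_i)=\fS\sigma_z(l)$ for a sieve system of dimension $4$, with $\fS\ll\varrho(\Delta)^4$. By the fundamental lemma, the line has total weight $\asymp\fS Z\prod_i\Lambda_z(m_i)$.

On the line, the product of the four values of $\kappa$ equals $\Theta(l)\1_{I'}(l)$. Here $I'$ is a progression of modulus at most $B$, and $\Theta(l)$ is the product of the four sequences
\[
F_{r_{ij}}\big(g_{r_{ij}}(m_in_j+lm_im_j)\Gamma\big),
\]
two of them conjugated. The congruence defining $I'$ can be absorbed into a bounded family. By Lemma~\ref{lem:sieve}(ii), with $w$ large in terms of $u$, the line contributes at most
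\[
\fS\prod_i\Lambda_z(m_i)\Big(\Big|\sum_{l\in I'}\sigma_w(l)\Theta(l)\Big|+O(e^{-cu}Z)\Big).
\]
The error terms sum to $O(e^{-cu}Xh^3)$ by Lemma~\ref{lem:count}(i). Fix $u$ so large that this is negligible against $\eps^4u^{-16}Xh^3$, and then fix $w$. From now on constants may depend on all fixed parameters except $K$.

\textbf{Step 2: restricting the types.}
Call a type \emph{round} if $|r_{12}|\geq h/A$, $\varrho(\Delta)\leq A$, and it has a representative $(v_1,\dots,v_4)$ with all $v_i\in[-L,L]^2$, where $L$ is as in Lemma~\ref{lem:round}. By that lemma, \eqref{eq:prescribed} and \eqref{eq:averages}, the other types contain $O(Xh^3/A)$ clusters. By Lemma~\ref{lem:count}(i) we may fix $A$ so large that they are negligible.

There are $O(h^4)$ round types. Fix such a representative for each. Its lines are indexed by vectors $\xi$ with $m_i=\xi\cdot v_i$, and the equations for $i=1,2$ show that $|\xi|\ll ML/|r_{12}|\ll Y$. Splitting $l$ into classes modulo $W$, we obtain
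\[
\sum_{\tau\text{ round}}\ \sum_\xi\prod_i\Lambda_z(\xi\cdot v_i)\Big|\sum_l\Theta(l)\Big|^*\gg Xh^3=h^4Y^2Z.
\]
By \eqref{eq:cell}, there are $\gg h^4$ round types for which $|\sum_l\Theta(l)|^*\gg Z$ on a set of $\xi$ of weight $\gg Y^2$.

\textbf{Step 3: applying Leibman's theorem.}
The sequence $\Theta$ comes from a function of mean zero on $(G/\Gamma)^4$. By Lemma~\ref{lem:nil}(iii), there are horizontal characters $\chi_{ij}$ of bounded modulus, not all trivial, such that for every $d\geq1$ the coefficient of $l^d$ in
\begin{equation}\label{eq:horizontal}
\sum_{ij}\chi_{ij}\circ g_{r_{ij}}(m_in_j+lm_im_j)
\end{equation}
is within $O(Z^{-d})$ of an integer. By the pigeonhole principle we may take the $\chi_{ij}$ independent of $\xi$ and of the type.

Write $\chi_{ij}\circ g_r(x)=\sum_d\alpha_{ij,d}(r)x^d$. We claim that for each $d\geq0$ there are $1\leq q\ll1$ and $\gg h^4$ of our types with
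\begin{equation}\label{eq:descent}
\|q\alpha_{ij,d'}(r_{ij})\|\ll X^{-d'}\qquad\text{for all }ij\text{ and all }d'>d.
\end{equation}
This is trivial when $d$ is at least the degree of the filtration. Suppose that it holds for some $d\geq1$, and multiply \eqref{eq:horizontal} by $q$. A term of degree $d'>d$ contributes an integer plus $O(X^{-d'}X^{d'-d}M^{2d})=O(Z^{-d})$ to the coefficient of $l^d$. Therefore
\[
\Big\|\sum_{ij}q\alpha_{ij,d}(r_{ij})(m_im_j)^d\Big\|\ll Z^{-d}
\]
on a set of $\xi$ of weight $\gg Y^2$. Lemma~\ref{lem:dioph} now gives \eqref{eq:descent} with $d-1$ in place of $d$, for a new $q$. This proves the claim.

Take $d=0$, one of the remaining types, and $ij$ with $\chi_{ij}$ non-trivial. For this type $F_{r_{ij}}\neq0$, since $\Theta$ does not vanish identically. The character $q\chi_{ij}$ contradicts the irrationality of $g_{r_{ij}}$ when $K$ is large.
\end{proof}

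\begin{lemma}[Almost periodicity]\label{lem:period}
For every bounded family $\cN$ and $\eps>0$ there is $Q\in\N$ such that the following holds for large $X$. If $\Psi_r\in\conv\cN$ for all $r$, and $t\in[0,X/Q]$ is a multiple of $Q$, then
\[
\cB(\Psi)-\cB(\Psi(\cdot+t))\ll\eps.
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $\Psi_r\in\cN$. Apply Lemma~\ref{lem:decomp} to each $\Psi_r$ on $[3X]$, with a function $K$ to be chosen. We obtain $T_r\leq T_1$ and $\Psi_r=\Psi_r'+\Psi_r''+O(\eps)$, where $\Psi_r'$ is made of the constants $c_I$ and $\Psi_r''$ of the parts with mean zero. The error is acceptable by \eqref{eq:trivial}.

For each $T$, the collection $(\Psi_r''\1_{T_r=T})_r$ is a sum of $O_T(1)$ collections of the kind in Lemma~\ref{lem:irrational}. So is its shift by $t$, because a shift by at most $X$ changes the irrationality parameter by a bounded factor. Choose $K(T)$ so large that these collections contribute at most $2^{-T}\eps$ in total. Then $\cB(\Psi'')$ and $\cB(\Psi''(\cdot+t))$ are $O(\eps)$.

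Finally, let $Q$ be a large multiple of $B_1\cdots B_{T_1}$. Then $\Psi_r'(x)=\Psi_r'(x+t)$ unless $x$ is within $X/Q$ of one of $O_{T_1}(1)$ points, which do not depend on $r$. These $x$ contribute $O(\eps)$ by \eqref{eq:trivial}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:typeII}}

\begin{proof}
It suffices to obtain the bound $O(\eps)$. Put $\Phi_j=0$ for $j\notin[h]$ and expand the square. The diagonal contributes $O(h^{-1}\log^2X)=o(1)$. After a change of variables, the mean square is $\cB(\Psi)+o(1)$, where
\[
\Psi_r(n)=\frac1h\sum_j\Phi_j(n-j)\overline{\Phi_{j-r}(n-j)}.
\]
Each $\Psi_r$ lies in the convex hull of a bounded family that depends only on $\cN$. Let $Q$ be as in Lemma~\ref{lem:period}. At the cost $O(\eps)$, we may replace $\Psi_r(n)$ by $\widetilde\Psi_r(n)=\E_t\Psi_r(n+t)$, with $t$ running over the multiples of $Q$ in $[0,X/Q]$.

Partition $(X,2X]$ into $O_{\eps,Q}(1)$ progressions $I$ of modulus $Q$ and diameter at most $\eps X/Q$, and choose $n_I\in I$. On $I$ we have $\widetilde\Psi_r(n)=\widetilde\Psi_r(n_I)+O(\eps)$. By \eqref{eq:trivial}, it is enough to show for each $I$ that $\cB((\widetilde\Psi_r(n_I)\1_I)_r)$ is arbitrarily small when $K$ is large.

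Let $x$ range over the integers in $[n_I,n_I+X/Q]$. Put $S_x(\alpha)=\sum_j\Phi_j(x)e(-\alpha j)$, and let $S_x'(\alpha)$ be the same sum restricted to $x+j\equiv n_I\pmod Q$. Substituting $x=n_I+t-j$, we find that
\[
\widetilde\Psi_r(n_I)=\int_0^1\omega(\alpha)e(\alpha r)\,d\alpha+o(1),\qquad \omega(\alpha)=\frac Qh\E_xS_x'(\alpha)\overline{S_x(\alpha)}.
\]
Parseval's identity gives $\int_0^1|\omega|\leq Q$.

Let $\mathfrak M$ be the set of $\alpha\in[0,1]$ with $\|q\alpha\|\leq K_1/h$ for some $q\leq K_1$. By Lemma~\ref{lem:linear}, the contribution of $\alpha\notin\mathfrak M$ is as small as we wish if $K_1$ is large. For $\alpha\in\mathfrak M$, split $j$ into classes modulo $q$. Partial summation and \eqref{eq:minor} give $S_x(\alpha)\ll K_1^2h/K$. As $\mathfrak M$ has measure $O(K_1^2/h)$, it follows that $\int_{\mathfrak M}|\omega|\ll QK_1^4/K$. By \eqref{eq:trivial}, this is negligible for large $K$.
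\end{proof}

\section{Nilsequence discorrelation in almost all intervals}\label{sec:discor}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
The integers $x\leq X/\log^{10}X$ are negligible. After a dyadic decomposition, it suffices to treat $X<x\leq2X$ with $h\leq\log^4X$. Define the seminorm
\[
\|f\|_\Phi=\Big(\E_{X<x\leq2X}\big|\E_{j\in[h]}f(x+j)\Phi_j(x)\big|^2\Big)^{1/2}.
\]
We may replace $\Lambda$ by $(\log X)\1_{\mathrm{prime}}$, since the difference has mean square $o(1)$ on $(X,3X]$.

Let $\eta>0$ be small and $z=X^\eta$. Let $M$ run over the numbers $2^iz\leq X^{1/2-\eta}$ with $i\geq0$. Write $a_M$ for the indicator of the primes in $[M,2M)$, and $b_M$ for the indicator of the integers with no prime factor below $2M$. Sorting integers by their least prime factor, we have on $(X,3X]$
\begin{equation}\label{eq:buchstab}
\1_{\mathrm{prime}}=\1_{(\cdot,\mathcal P(z))=1}-\sum_Ma_M*b_M-\1_{E_1}-\1_{E_2}.
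\end{equation}
Here $E_1$ consists of composite numbers with all prime factors above $X^{1/2-\eta}$. The set $E_2$ consists of numbers whose two least prime factors, counted with multiplicity, lie in the same range $[M,2M)$. The upper bound sieve gives
\[
|E_1|\ll\frac{\eta X}{\log X},\qquad |E_2|\ll_\eta\frac X{\log X}\sum_M\Big(\sum_{M\leq p<2M}\frac1p\Big)^2\ll_\eta\frac X{\log^2X}.
\]

\textbf{The exceptional sets.} For $f\geq0$, the Cauchy--Schwarz inequality gives
\[
\|f\|_\Phi^4\leq\E_x\E_jf(x+j)\cdot\E_x\big(\E_jf(x+j)\big)^3.
\]
By Lemma~\ref{lem:shifted} with $k=3$, the second factor is $O(1)$ for $f=(\log X)\1_{E_1}$ and $O_\eta(1)$ for $f=(\log X)\1_{E_2}$. These functions therefore have seminorms $O(\eta^{1/4})$ and $o(1)$.

\textbf{The sifted term.} After multiplication by $\log X$, the first term on the right of \eqref{eq:buchstab} is $\Lambda_z$ times a constant of size $O(1/\eta)$. Expanding the square and applying Lemma~\ref{lem:shifted} with $k=2$ gives
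\begin{equation}\label{eq:models}
\|\Lambda_z-\Lambda_w\|_\Phi^2\ll e^{-c/\eta}+o_w(1)+o(1).
\end{equation}
Splitting $j$ into classes modulo $W$ and using \eqref{eq:minor} gives $\|\Lambda_w\|_\Phi\leq W/K$.

\textbf{The type II terms.} There are $O(\log X)$ values of $M$, and Proposition~\ref{prop:typeII} applies to $(\log X)^2a_M*b_M$. By the triangle inequality, $\|(\log X)\sum_Ma_M*b_M\|_\Phi$ is arbitrarily small if $K$ is large in terms of $\eta$.

Choosing $\eta$ small, then $w$ large, and then $K$ large completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discor}]
Let $h=\min\{H,\lfloor\log^3X\rfloor\}$. We show that, uniformly for $\Phi_j\in\cN$,
\begin{equation}\label{eq:block}
\E_{x\in[3X]}\big|\E_{j\in[h]}(\Lambda-\Lambda^\sharp)(x+j)\Phi_j(x)\big|^2=o(1).
\end{equation}
The theorem follows on covering $[H]$ by at most $2H/h$ blocks of length $h$, and \eqref{eq:fixed} is the case $\Phi_j(x)=\Phi(x+j)$.

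Let $\eps>0$, let $K$ be a large integer, and put $Q=(4K)!$ and $w=4K+1$. As $R=X^{o(1)}$, the proof of \eqref{eq:models} shows that replacing $\Lambda^\sharp$ by $\Lambda_w$ costs $o_w(1)+o(1)$ in mean square.

Split $[h]$ into $10K$ equal intervals, and each of these into classes modulo $Q$. Call the resulting progressions \emph{cells}. Let $\Phi_j^\sharp$ be the average of $\Phi_{j'}$ over the cell containing $j$, and put $\Phi_j^\flat=\Phi_j-\Phi_j^\sharp$. Then $\Phi_j^\flat/2\in\conv\cN$, and $\Phi_j^\flat(x)$ sums to zero over each cell. Since $\Lambda_w(x+j)$ is constant on cells,
\[
\E_j(\Lambda-\Lambda_w)(x+j)\Phi_j(x)=\E_j\Lambda(x+j)\Phi_j^\flat(x)+\E_j(\Lambda-\Lambda_w)(x+j)\Phi_j^\sharp(x).
\]

A progression in $[h]$ of modulus above $4K$ has at most $h/(4K)+1$ elements. One of smaller modulus is a union of cells, apart from at most $h/(5K)+2$ elements. So the sequences $\Phi_j^\flat/2$ satisfy \eqref{eq:minor}. By Theorem~\ref{thm:minor}, the first term has mean square at most $\eps$ if $K$ is large.

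For the second term we use the theorem of Selberg \cite{Selberg} and Prachar \cite{Prachar}. On GRH, for fixed $Q$, $(a,Q)=1$ and $1\leq y\leq X$,
\begin{equation}\label{eq:selberg}
\int_0^{4X}\Big|\sum_{\substack{x<n\leq x+y\\ n\equiv a\ (\mathrm{mod}\ Q)}}\Lambda(n)-\frac y{\varphi(Q)}\Big|^2dx\ll_QXy\log^2X.
\end{equation}
The classes with $(a,Q)>1$ are negligible. Hence the average of $(\Lambda-\Lambda_w)(x+j)$ over any one cell has mean square $O_K(h^{-1}\log^2X)=o(1)$. As $\Phi_j^\sharp(x)$ is constant on cells, the second term has mean square $o(1)$. This proves \eqref{eq:block}.
\end{proof}

\section{Higher order uniformity of prime tuples}\label{sec:tuples}

In this section $z=X^{1/u}$ with $u$ large and fixed. We redefine $\Lambda$ to be zero on the powers of primes below $z$. This alters $O(z\log X)$ values and affects none of the conclusions. Now $\Lambda\ll u\Lambda_z$ on $[3X]$.

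\begin{proposition}[Discorrelation for tuples]\label{prop:tuples}
Assume GRH and \eqref{eq:range}. For fixed $k$ and every bounded family $\cN$,
\[
\E_{\bh\in[H]^k}\sup_{\Phi\in\cN}\big|\E_{n\in[X]}(\Lambda_\bh(n)-\Lambda_\bh^\sharp(n))\Phi(n)\big|=o(1).
\]
\end{proposition}

\begin{proof}
Covering $[H]$ by blocks, we may let each $h_i$ range over an interval of length $h$ in $[2X]$, with $h$ as in \eqref{eq:block}. Write $f=\Lambda-\Lambda^\sharp$ and $\bh'=(h_2,\dots,h_k)$. By telescoping and symmetry, it suffices to bound
\[
\E_{n,\bh'}\prod_{i\geq2}g_i(n+h_i)\,|A(n,\bh')|,\qquad A(n,\bh')=\E_{h_1}f(n+h_1)\Phi_\bh(n),
\]
for $g_i\in\{\Lambda,\Lambda^\sharp\}$ and arbitrary $\Phi_\bh\in\cN$. We have $g_i\ll u\Lambda_{y_i}$ with $y_i\in\{z,R\}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:shifted}, the square of our average is
\begin{equation}\label{eq:weightedA}
\ll u^{2k}\,\E_{n,\bh'}\prod_{i\geq2}\Lambda_{y_i}(n+h_i)\,|A(n,\bh')|^2.
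\end{equation}

We replace the factors $\Lambda_{y_i}$ by $\Lambda_w$, one at a time. At the $i$th step let $\omega$ be the product of the other $k-2$ factors. Expanding $|A|^2$ duplicates $h_1$ to $h_1'$; let $\widetilde\bh$ be $\bh$ with $h_1'$ in place of $h_1$. The average in \eqref{eq:weightedA} changes by
\[
\E\,\omega f(n+h_1)f(n+h_1')\,\Xi,\qquad \Xi=\E_{h_i}(\Lambda_{y_i}-\Lambda_w)(n+h_i)\Phi_\bh(n)\overline{\Phi_{\widetilde\bh}(n)},
\]
where the outer average is over all variables except $h_i$. We have $f\ll u\lambda$ with $\lambda=\Lambda_z+\Lambda_R$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:shifted}, the square of this change is
\[
\ll u^4\,\E\,\omega\lambda(n+h_1)\lambda(n+h_1')|\Xi|^2.
\]

Expand $|\Xi|^2$. We obtain $O(1)$ averages as in Lemma~\ref{lem:shifted}, with $k+2$ independent shifts. In each, the nilsequence is a product of four members of $\cN$. Replacing every sieve weight by $\Lambda_w$ costs $O(e^{-cu}+o_w(1)+o(1))$, and the resulting terms cancel.

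When all the factors in \eqref{eq:weightedA} have become $\Lambda_w$, the average is $O_w(\E|A|^2)$. This is $o(1)$ by \eqref{eq:block}. Thus \eqref{eq:weightedA} is $\ll u^{2k+2}(e^{-cu}+o_w(1)+o(1))^{1/2}$. Let $X\to\infty$, then $w\to\infty$, and then $u\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gowers}]
We may assume that $s\geq2$. Fix $\delta>0$ and a large $B$, and fix $u$ in terms of $k$ and $s$. By \eqref{eq:averages}, all but a proportion $O(1/B)+o(1)$ of the tuples have $\Delta=\prod_{i<j}(h_i-h_j)\neq0$ and $\varrho(\Delta)\leq B$. Consider such a tuple and put $\Omega_p=\{-h_1,\dots,-h_k\}$.

If some $\Omega_p$ is all of $\Z/p\Z$, then $\Lambda_\bh=\Lambda_\bh^\sharp=0$. Otherwise we have a sieve system of dimension $k$, and the singular series $\fS=\prod_p(1-|\Omega_p|/p)(1-1/p)^{-k}$ satisfies $1\ll\fS\ll B^k$. Since $\fs_R(\Delta)=o(1)$, we have
\[
\Lambda_\bh\ll\fS\sigma_z,\qquad \Lambda_\bh^\sharp=(1+o(1))\fS\sigma_R.
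\]

For $b\in[W]$ with $\sigma_w(b)\neq0$ put
\[
F_b(n)=\frac{(\Lambda_\bh-\Lambda_\bh^\sharp)(Wn+b)}{\fS\,\sigma_w(b)}.
\]
Let $\nu$ be the average of the two functions $\nu_b$ that Lemma~\ref{lem:sieve}(i) attaches to $\sigma_z$ and to $\sigma_R$. Then $F_b\ll\nu$ with a constant independent of $w$, and $\|\nu-1\|_{U^{2s}[X/W]}=o_w(1)+o(1)$. Take $w$ large in terms of $\delta$.

If $\|F_b\|_{U^s[X/W]}>\delta$, then Lemma~\ref{lem:nil}(ii) shows that $F_b$ has correlation $\gg_\delta1$ with a member $\Phi$ of a bounded family. The sequences $\1_{n\equiv b\,(\mathrm{mod}\,W)}\Phi((n-b)/W)$ lie in a bounded family depending only on $\delta,w,k,s$. So Proposition~\ref{prop:tuples} shows that, apart from $o(H^k)$ further tuples,
\begin{equation}\label{eq:Wtrick}
\|F_b\|_{U^s[X/W]}\leq\delta\qquad\text{for every such }b.
\end{equation}

Now split the variables in the Gowers norm into classes modulo $W$, and apply the Gowers--Cauchy--Schwarz inequality in each class. This gives
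\[
\|\Lambda_\bh-\Lambda_\bh^\sharp\|_{U^s[X]}^{2^s}\ll(\delta\fS)^{2^s}\,\E_{(b,\mathbf t)\in(\Z/W\Z)^{s+1}}\prod_{\boldsymbol\omega\in\{0,1\}^s}\sigma_w(b+\boldsymbol\omega\cdot\mathbf t)+o(1).
\]
The last average is $\prod_{p<w}(1+O(p^{-2}))\ll1$. Letting $\delta\to0$ and then $B\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We keep the notation of the last proof, with $s$ and $u$ large in terms of $k,d,t,L$. If some $\Omega_p$ is all of $\Z/p\Z$, the sum and the main term both vanish. Otherwise let $w\to\infty$ sufficiently slowly, and put $f_b(n)=\Lambda_\bh(Wn+b)/(\fS\sigma_w(b))$. By \eqref{eq:Wtrick}, and by Lemma~\ref{lem:sieve}(i) for $\sigma_R$, almost all of the tuples under consideration satisfy
\[
\|f_b-1\|_{U^s[X/W]}=o(1)\qquad\text{whenever }\sigma_w(b)\neq0.
\]
For any $b_1,\dots,b_t$, the functions $f_{b_i}$ and $1$ are bounded by a constant times the average of $1,\nu_{b_1},\dots,\nu_{b_t}$. This average satisfies the linear forms condition by Lemma~\ref{lem:sieve}(i).

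Split $\mathbf n$ into classes $\mathbf a$ modulo $W$. In each class, pass to normal form by \cite[Lemma 4.4]{GT10} and apply the generalised von Neumann theorem \cite[Proposition 7.1]{GT10}, whose proof uses only the linear forms condition. It allows us to replace every $f_{b_i}$ by $1$. The sum in the theorem therefore equals
\[
\fS^t\,\E_{\mathbf a}\prod_i\sigma_w(\psi_i(\mathbf a))\cdot\big(\vol(\mathcal K)+o(X^d)\big).
\]
Let $\fS^{(p)}$ be the factor of $\fS$ at $p$. The constant in front is $\prod_{p<w}\beta_p\prod_{p\geq w}(\fS^{(p)})^t$, and it is $O_B(1)$. Any two of the forms are jointly equidistributed modulo each large prime, so $\beta_p=(\fS^{(p)})^t(1+O(p^{-2}))$. The constant is thus $\prod_p\beta_p+o(1)$. Letting $B\to\infty$ slowly finishes the proof.
\end{proof}

\section{The Diophantine lemma}\label{sec:dioph}

It remains to prove Lemma~\ref{lem:dioph}. We first show that the coefficients of $\Pi$ are close to rationals of bounded denominator. We then separate the four functions $\alpha_{ij}$ by moving one vector of the quadruple while keeping the others fixed.

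\begin{proof}[Proof of Lemma~\ref{lem:dioph}]
All constants may depend on $d,\delta,\eta,u$.

\textbf{Step 1: a single quadruple.}
Let $\theta_0,\dots,\theta_{2d}$ be the coefficients of $\Pi$. The weights in \eqref{eq:weighted} are $O(\log^4X)$, so $\|\Pi(\xi)\|\ll Z^{-d}$ for $\gg Y^2/\log^4X$ vectors $\xi$. By Lemma~\ref{lem:vino},
\begin{equation}\label{eq:crude}
\theta_e=\frac{a_e}q+O\big(Z^{-d}Y^{-2d}\log^{O(1)}X\big),\qquad q\leq\log^{O(1)}X,
\end{equation}
where we may assume that $(q,a_0,\dots,a_{2d})=1$.

Cover the range of $\xi$ by squares of side $Y/\log^CX$, with $C$ large, and split each into classes modulo $q$. By \eqref{eq:crude}, $\Pi$ varies by at most $Z^{-d}$ modulo $1$ on each of the resulting sets. By \eqref{eq:cell} and \eqref{eq:weighted}, those sets which contain a vector counted in \eqref{eq:weighted} have $\gg\varrho(q)^{-4}Y^2$ points in total. At all of these points $\|\Pi(\xi)\|\ll Z^{-d}$.

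A second application of Lemma~\ref{lem:vino} gives $q'\ll\varrho(q)^{O(1)}$ with
\[
\|q'\theta_e\|\ll\varrho(q)^{O(1)}Z^{-d}Y^{-2d}\qquad\text{for all }e.
\]
Comparison with \eqref{eq:crude} shows that $q\mid q'a_e$ for all $e$, so $q\mid q'$. Hence $q\ll\varrho(q)^{O(1)}$, which forces $q\ll1$ and $q'\ll1$. Taking a common multiple, we find one $q_0\ll1$ such that
\begin{equation}\label{eq:coeffs}
\|q_0\theta_e\|\ll(ZY^2)^{-d}=(h/X)^d
\end{equation}
for all $e$ and all quadruples in $\mathcal G$.

\textbf{Step 2: eliminating three of the unknowns.}
Evaluate $\Pi$ at the integer vector $\xi$ defined by $\xi\cdot v=\det(v_2,v)$. It has length $O(\sqrt h)$, and the two terms of $\Pi$ with $i=2$ vanish there. So \eqref{eq:coeffs} gives
\begin{equation}\label{eq:evaluate}
\big\|q_0r_{21}^d\big(\alpha_{13}(r_{13})r_{23}^d+\alpha_{14}(r_{14})r_{24}^d\big)\big\|\ll h^{2d}X^{-d}.
\end{equation}

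Suppose that $(v_1,v_2,v_3,v_4)$ and $(v_1,v_2',v_3,v_4)$ both lie in $\mathcal G$, and write $r_{2j}'=\det(v_2',v_j)$. The two quadruples have the same $r_{13}$ and $r_{14}$. Multiply \eqref{eq:evaluate} by $(r_{21}'r_{24}')^d$, multiply its analogue for $v_2'$ by $(r_{21}r_{24})^d$, and subtract. This removes $\alpha_{14}$ and leaves
\begin{equation}\label{eq:eliminated}
\|q_0\Upsilon\,\alpha_{13}(r_{13})\|\ll h^{4d}X^{-d},\qquad
\Upsilon=(r_{21}r_{21}')^d\big((r_{23}r_{24}')^d-(r_{23}'r_{24})^d\big).
\end{equation}

Regard $\Upsilon$ as a form of degree $5d$ in the six coordinates of $(v_2,v_2',v_4)$. Its coefficients $c_{\mathbf e}$ are integer polynomials, homogeneous of degree $2d$ in $v_1$ and of degree $d$ in $v_3$.

Over any field, $\Upsilon$ is a non-zero polynomial whenever $v_1,v_3\neq0$. Indeed, $r_{21}r_{21}'$ is a non-zero polynomial, and the last factor is non-zero when $v_2=v_4$ is parallel to neither $v_3$ nor $v_2'$. Applying this modulo each prime shows that the $c_{\mathbf e}$ have greatest common divisor $1$ when $v_1$ and $v_3$ are primitive. Applying it over $\R$ and using compactness shows that $\max_{\mathbf e}|c_{\mathbf e}|\asymp|v_1|^{2d}|v_3|^d$.

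\textbf{Step 3: averaging over the quadruples.}
Let $K$ be large. Let $\mathcal G'$ be the set of quadruples in $\mathcal G$ for which no $1\leq q\leq K$ satisfies $\|q\alpha_{13}(r_{13})\|\leq KX^{-d}$. Suppose that $|\mathcal G'|\geq|\mathcal G|/8$, and put $L=\sqrt h/\delta$.

Only $O(\eps^2L^8)$ quadruples have $|v_1|\leq\eps L$ or $|v_3|\leq\eps L$. So we can fix $v_1,v_3$ of length $\gg L$ that occur in $\gg L^4$ members of $\mathcal G'$. This also fixes $\alpha=\alpha_{13}(r_{13})$. By the Cauchy--Schwarz inequality, \eqref{eq:eliminated} holds for $\gg L^6$ triples $(v_2,v_2',v_4)$. Lemma~\ref{lem:vino} now gives $1\leq q\ll1$ with
\[
\|qc_{\mathbf e}\alpha\|\ll h^{4d}X^{-d}L^{-5d}\ll L^{3d}X^{-d}\qquad\text{for all }\mathbf e.
\]

The $c_{\mathbf e}$ have no common factor, so B\'ezout's identity gives $\|q\alpha\|\ll L^{O(1)}X^{-d}$. This is so small that $\|qc_{\mathbf e}\alpha\|=|c_{\mathbf e}|\,\|q\alpha\|$. Taking the largest coefficient, we obtain $\|q\alpha\|\ll X^{-d}$. For large $K$ this contradicts the definition of $\mathcal G'$.

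Therefore $|\mathcal G'|<|\mathcal G|/8$. The hypotheses are symmetric under interchanging the indices $1,2$ or the indices $3,4$, so the same holds for the other three pairs $ij$. The lemma follows with $q=K!$.
\end{proof}

\end{document}
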